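\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ind}{\boldsymbol{1}}
\newcommand{\gep}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sh}{\mathsf{s}}
\newcommand{\ch}{\mathsf{c}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\tP}{\widetilde{\Psi}}

\title[Exact asymptotics of the critical slope]{Copolymer at a selective interface:
exact asymptotics of the critical slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a random copolymer whose excursions away from the interface have length $n$
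with probability of order $n^{-1-\alpha}$. At weak coupling its critical curve has a
universal slope $K_c(\alpha)$. Bolthausen, den Hollander and Opoku conjectured that
$K_c(\alpha)=(2+\alpha)/(2+2\alpha)$ for every $\alpha>0$, and this is known for
$\alpha>1$. We prove that the conjecture is false, in both directions:
\[
K_c(\alpha)-\frac1{1+\alpha}\sim2\alpha^2\quad(\alpha\downarrow0),\qquad
K_c(\alpha)-\frac34\sim\frac{(2(1-\alpha))^{1/4}}{4\sqrt\pi}\quad(\alpha\uparrow1).
\]
For the simple random walk with a pinning term $\beta$, we show that the slope exceeds
$2/3$ by an explicit multiple of $|\beta|^{-4/3}$ as $\beta\to-\infty$. It follows that
the slope is strictly increasing in $\beta$, which answers a question of P\'etr\'elis.
The proof is a coarse graining on infinitely many scales, whose upper and lower bounds
meet on the critical manifold of the Derrida--Retaux equation.
\end{abstract}

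\maketitle

\section{Introduction and main results}

\subsection{The discrete model}
Let $S$ be a simple random walk, seen as a chain of monomers near the interface between
two solvents. Put $\Delta_i=1$ if its $i$-th bond lies below the interface and
$\Delta_i=0$ otherwise. The monomers carry i.i.d.\ charges $w_i$, which are bounded,
symmetric and of variance one. For $\lambda>0$, $h\ge0$ and $\beta\in\mathbb R$, the
excess free energy is
\[
\Psi(\beta,\lambda,h)=\lim_{N\to\infty}\frac1N\,\E\log E\exp\Big(
-2\lambda\sum_{i=1}^N(w_i+h)\Delta_i+\beta\sum_{i=1}^N\ind_{\{S_i=0\}}\Big).
\]
Here $E$ averages over the path and $\E$ over the disorder. Only the lengths and signs
of the excursions matter. In the general model the signs are fair and independent, and
the lengths are i.i.d., equal to $n$ with probability $(c+o(1))n^{-1-\alpha}$. Up to
periodicity, the simple random walk has $\alpha=1/2$. Throughout the paper
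\[
\theta=\frac1{1+\alpha}.
\]

\subsection{The continuous model}
Let $\alpha\in(0,1)$ and let $(\mathcal S_l)_{l\ge0}$ be the subordinator with Laplace
exponent $2s^\alpha$. Its jump intervals are the excursions, and they receive
independent fair signs. The excursions of each sign have the L\'evy density
\[
k(t)=c_\alpha t^{-1/\theta},\qquad c_\alpha=\alpha/\Gamma(1-\alpha).
\]
Let $\Delta_t$ be the indicator that $t$ lies in a negative excursion, and let the
local time $l_t$ be the inverse of $\mathcal S$. The disorder is an independent
Brownian motion $B$. We set
\begin{equation}\label{cont}
X_t=B_t-\frac{mt}2,\qquad Z_t=E\exp\Big(\int_0^t\Delta_s\,dX_s-\nu l_t\Big),
\end{equation}
and $\tP(\alpha,\nu,m)=\lim_{t\to\infty}t^{-1}\E\log Z_t$. We have used scaling to take
$\lambda=1/2$, so that $m$ stands for $h/\lambda$. We only need the cases $\nu=0$ and
$\alpha=1/2$. In these cases the limit exists, is non-negative, and is non-increasing
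in $m$, by \cite{CG} and \cite{Pet} respectively.

\subsection{Localized and delocalized regimes}
The polymer is localized if its excess free energy is positive, and delocalized
otherwise. The discrete critical curve is
$h_c^\beta(\lambda)=\inf\{h\ge0:\Psi(\beta,\lambda,h)=0\}$. For the continuous model, put
\begin{align*}
K_c(\alpha)&=\inf\{m\ge0:\tP(\alpha,0,m)=0\},\\
K_c^\beta&=\inf\{m\ge0:\tP(1/2,-\beta/\sqrt2,m)=0\}.
\end{align*}
The second quantity is the one introduced in \cite{Pet}. Indeed, the Brownian local
time is $\sqrt2\,l_t$, and passing from $\lambda=1$ to $\lambda=1/2$ divides $\beta$
by two. The two models are related by the following known result.

\begin{theorem}[\cite{BdH,CG,Pet}]\label{known}
For $\alpha\in(0,1)$ we have
$\lim_{\lambda\downarrow0}h_c^0(\lambda)/\lambda=K_c(\alpha)$. For the simple random
walk and $\beta\in\mathbb R$ we have
$\lim_{\lambda\downarrow0}h_c^{\lambda\beta}(\lambda)/\lambda=K_c^\beta$. The function
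$\beta\mapsto K_c^\beta$ is finite, convex and non-decreasing.
\end{theorem}

\subsection{Discussion of the model and main results}

\subsubsection{Former results about the slope}
The value of the slope has been a central question since the work of Bolthausen and
den Hollander \cite{BdH}; see the survey \cite{CGT}. Annealing gives $K_c(\alpha)\le1$,
and Toninelli \cite{T09} showed that this inequality is strict. The rare stretch
strategy of Bodineau and Giacomin \cite{BG}, inspired by Monthus \cite{Mon}, gives
$K_c(\alpha)\ge\theta$. This bound was improved for large enough $\alpha$ in
\cite{BGLT}, and for all $\alpha$ by Bolthausen, den Hollander and Opoku \cite{BdHO}.
These authors conjectured \cite[Section 1.5]{BdHO} that
\begin{equation}\label{conj}
\lim_{\lambda\downarrow0}\frac{h_c^0(\lambda)}\lambda
=\frac{1+\theta}2=\frac{2+\alpha}{2(1+\alpha)}\qquad\text{for every }\alpha>0
\end{equation}
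(their exponent is our $1+\alpha$). Berger, Caravenna, Poisat, Sun and Zygouras
\cite{BCPSZ} proved \eqref{conj} when the excursions have finite mean, so in
particular for $\alpha>1$. At $\alpha=1/2$ the formula gives $5/6$, which is
compatible with the simulations of \cite{CGG}.

Concerning the pinning term, fractional moments show that at fixed $\lambda$ a strong
enough depinning lowers the critical curve; see \cite{T08} for the method and
\cite{dHO} for a variational study. This does not cover a depinning of order $\lambda$.
P\'etr\'elis \cite{Pet} asked whether $K_c^\beta<K_c^0$ for some $\beta<0$, and
suggested looking for an exact computation in the Brownian model.

\subsubsection{Main results}
We determine the behavior of the slope at both ends of the interval $0<\alpha<1$.

\begin{theorem}\label{main1}
We have
\begin{align}
K_c(\alpha)&=\frac1{1+\alpha}+(2+o(1))\,\alpha^2
&&\text{as }\alpha\downarrow0,\label{at0}\\
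K_c(\alpha)&=\frac34+(1+o(1))\,\frac{(2(1-\alpha))^{1/4}}{4\sqrt\pi}
&&\text{as }\alpha\uparrow1.\label{at1}
\end{align}
In particular \eqref{conj} is false. The true slope is strictly smaller than the
conjectured one for all $\alpha$ close to $0$, and strictly larger for all $\alpha<1$
close to $1$.
\end{theorem}

The last assertion holds because the conjectured value is $1-\alpha/2+O(\alpha^2)$
near $0$ and $3/4+O(1-\alpha)$ near $1$. Our second result concerns the simple random
walk.

\begin{theorem}\label{main2}
As $\beta\to-\infty$,
\begin{equation}\label{dep}
K_c^\beta=\frac23+\Big(\frac{16}{27\,(4\pi)^{2/3}\,\Gamma(2/3)^2}+o(1)\Big)
|\beta|^{-4/3}.
\end{equation}
Moreover $\beta\mapsto K_c^\beta$ is strictly increasing on $\mathbb R$, and
$K_c^\beta>2/3$ for every $\beta$.
\end{theorem}

Thus every depinning term $\lambda\beta$ with $\beta<0$ shrinks the localized phase
at weak coupling, and none brings the slope down to the rare stretch value.

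\begin{rem}
We do not decide whether $K_c(1/2)=5/6$. Theorem \ref{main1} shows that this value, if
correct, is not an instance of the general formula \eqref{conj}.
\end{rem}

In the three limits, localization is produced by rare favorable stretches of disorder.
They combine into clusters, then into clusters of clusters, and so on. We show that the
threshold is that of the equation
\begin{equation}\label{DR}
\partial_s\rho_s=\partial_x\rho_s+\rho_s*\rho_s\qquad(x>0),
\end{equation}
namely $\int x\rho_0(dx)=1/2$. This equation is due to Derrida and Retaux \cite{DR},
who obtained it from a toy model of depinning; the role of rare events had been
stressed by Tang and Chat\'e \cite{TC}. The fact that the sign of
$2\int x\rho_s(dx)-1$ is preserved is the continuous form of an observation of Collet,
Eckmann, Glaser and Martin \cite{CEGM}. We borrow these ideas, and prove all that we
need about them. We also use the rare stretches of \cite{BG}, and the combination of
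fractional moments and changes of measure of \cite{T08,DGLT,T09}.

\subsection{Organization of the paper}
Section \ref{prep} contains four lemmas and a technical statement, Theorem \ref{tech},
which covers the three limits at once. In Section \ref{proofs} we deduce the main
results from it and then prove it in six steps. An exact computation is left to the
appendix.

\section{Preparation}\label{prep}

From now on $\nu\ge0$, $m>0$, $\chi=1/(1+\nu)$ and $\gep=1-\alpha$.

\subsection{Kernels}
A kernel is a non-negative random function $V(a,b)$ of $a<b$, extended by $0$. We write
\[
(VV')(a,b)=\int V(a,s)V'(s,b)\,ds,\qquad V[I,I']=\int_I\int_{I'}V(a,b)\,db\,da,
\]
and we identify a function $f$ with the kernel $f(b-a)$.

The potential density of $\mathcal S$ is $u(t)=t^{\alpha-1}/(2\Gamma(\alpha))$. Let
$E_{a,b}$ be the law of the signed excursions started at $a$ and conditioned to have a
contact at $b$, and let $l$ be their total local time. The Green kernel and the mass of
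an interval are
\[
G(a,b)=u(b-a)\,E_{a,b}\exp\Big(\int_a^b\Delta\,dX-\nu l\Big),\qquad
M(I)=c_\alpha G[I,I].
\]
The variable $G(a,b)$ depends only on the increments of $B$ in $[a,b]$.

We use two consequences of the Poisson structure of the excursions. First, mark an
excursion of sign $\pm$ and length $t$ with probability $\pi_\pm(t)$, where
$\int k\pi_\pm<\infty$. If $G^\circ$ is the part of $G$ coming from paths without
marks, then
\begin{equation}\label{marks}
G=\sum_{i\ge0}G^\circ(K^\circ G^\circ)^i,\qquad
K^\circ(a,b)=(k\pi_+)(b-a)+(k\pi_-)(b-a)\,e^{X_b-X_a}.
\end{equation}
Second, let $I_1<\dots<I_n$ be non-overlapping subintervals of $I$. Keeping the paths
that go from each $I_i$ to $I_{i+1}$ in one positive excursion, we get
\begin{equation}\label{glue}
M(I)^\theta\ge\prod_{i=1}^nM(I_i)^\theta\,
\prod_{i=1}^{n-1}\operatorname{diam}(I_i\cup I_{i+1})^{-1}.
\end{equation}

\subsection{Technical lemmas}

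\begin{lemma}\label{crit}
{\rm(i)} If $\E M([0,t])^p=O(t)$ as $t\to\infty$ for some $p>0$, then $\tP=0$.

{\rm(ii)} Let $\xi$ be a bounded function of the increments of $B$ in $[0,\ell]$, with
$0\le\xi\le M([0,\ell])^\theta/\ell$ and $\E\xi<1$. If
$(1-\E\xi)\,\E[\xi(\log\xi-1)]>1$, then $\tP>0$.
\end{lemma}

\begin{proof}
(i) Put $\bar k(t)=\int_t^\infty k$. Decomposing at the last contact,
\[
Z_t=\int_0^tG(0,s)\,\bar k(t-s)\,(1+e^{X_t-X_s})\,ds.
\]
Since $\E\sup_{s\le t}(X_t-X_s)\le1/m$, stationarity gives
$\E\log Z_{b-a}\le C+\E\log(G\bar k)(a,b)$. Average this over $a\in[0,1]$ and
$b\in[t-1,t]$. As $\int_0^1\bar k<\infty$, Jensen's inequality yields
$t\tP-o(t)\le C+p^{-1}\log\E M([0,t])^p$.

(ii) Let $\xi_1,\xi_2,\dots$ be the copies of $\xi$ attached to consecutive intervals
of length $\ell$. Let $j_*$ be the first $j$ with $\xi_j\ge j$, and put
$\Theta=\xi_{j_*}/(j_*+1)$. If there is no such $j$, which is known after
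$\|\xi\|_\infty$ trials, put $\Theta=0$. Since $\sum_{j\ge1}\PP(\xi\ge j)\le\E\xi$,
\[
\E\Theta\ge(1-\E\xi)\,\E\Big[\xi\sum_{1\le j\le\xi}\frac1{j+1}\Big]>1.
\]
Restarting the procedure each time it ends gives i.i.d.\ variables $\Theta_i$ with
values in $\{0\}\cup[1/2,C]$. By \eqref{glue},
$M([0,Cn])^\theta\ge\ell\,\Theta_1\cdots\Theta_n$. The non-zero values of this product
lie in $O(n)$ dyadic intervals, and its mean grows exponentially. For large $n$ there
is therefore $y>0$ such that, with $\ell'=Cn$,
\[
\varpi:=\PP\big(M([0,\ell'])^\theta\ge y\big)>2\ell'/y.
\]
Cut $[1,t]$ into blocks of length $\ell'$. Let $I_1,\dots,I_N$ be those with
$M^\theta\ge y$, and let $I_0=[0,1]$. The numbers
$d_i=\operatorname{diam}(I_{i-1}\cup I_i)$ have sum at most $2t$. As in \eqref{glue},
\[
Z_t\ge\bar k(t)\int_0^1G(0,s)\,ds\,\prod_{i=1}^N\Big(\frac y{d_i}\Big)^{1/\theta}
\ge\bar k(t)\int_0^1G(0,s)\,ds\,\Big(\frac{yN}{2t}\Big)^{N/\theta}.
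\]
By Jensen's inequality $\E\log\int_0^1G(0,s)\,ds>-\infty$. Since $N/t\to\varpi/\ell'$,
we obtain $\theta\tP\ge(\varpi/\ell')\log(y\varpi/(2\ell'))>0$.
\end{proof}

The next lemma is proved in the appendix.

\begin{lemma}\label{duf}
Let $\theta\in(0,1]$, $\sigma>0$ and
$A_R=\int_0^Re^{\sigma B_t-\sigma^2\theta t/2}\,dt$. If $A'_\infty$ is an independent
copy of $A_\infty$, then
\begin{equation}\label{zeta}
\lim_{R\to\infty}\frac{\E A_R^\theta}R=\E(A_\infty+A'_\infty)^{\theta-1}
=\zeta:=\Big(\frac{\sigma^2}2\Big)^{1-\theta}\frac\theta{\Gamma(\theta)}.
\end{equation}
\end{lemma}

\begin{lemma}\label{link}
Let $\alpha\le1/2$ and let $J$ have Laplace transform
$(\nu+s^\alpha+(s+1)^\alpha)^{-1}$. Then $\int J=\chi$ and $0\le J\le18\chi^2k$.
Moreover $J(t)\le(1+o(1))\chi^2k(t)$ as $t\to\infty$, uniformly in $\alpha$ and $\nu$.
\end{lemma}

\begin{proof}
For $y>0$ put $\phi(y)=\nu+e^{i\pi\alpha}y^\alpha+(1-y+i0)^\alpha$. The three terms lie
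in the closed first quadrant. Hence $|\phi|\ge\max(\nu,1/2)\ge1/(3\chi)$, and
$|\phi(y)|\ge(1-y)/\chi$ for $y<1$. Laplace inversion along the negative axis gives
\[
J(t)=\frac1\pi\int_0^\infty e^{-yt}\,\frac{\operatorname{Im}\phi(y)}{|\phi(y)|^2}\,dy,
\qquad\text{while}\qquad
k(t)=\frac{\sin\pi\alpha}\pi\int_0^\infty e^{-yt}y^\alpha\,dy.
\]
Now $\operatorname{Im}\phi(y)$ equals $y^\alpha\sin\pi\alpha$ for $y<1$, and is at most
twice that quantity for all $y$. This gives the first bound. For the second, split the
integral at $y=t^{-1/2}$.
\end{proof}

When $\alpha$ is close to $1$, most of the time is spent in very short excursions, and
their signs average out. For $\nu=0$, the part of $G(a,b)$ coming from paths with no
excursion longer than $1$ is
\begin{equation}\label{short}
u(b-a)\,e^{(X_b-X_a)/2+(b-a)/8}\,D(a,b),
\end{equation}
where
\[
D(a,b)=E_{a,b}\prod_e\Big(\ind_{\{|e|\le1\}}\cosh(X_e/2)\,e^{-|e|/8}\Big).
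\]
The product runs over the excursions, and $X_e$ is the increment of $X$ over $e$. We
denote by $\E^v$ any expectation under which $B$ has a deterministic, possibly
time-dependent, drift bounded by $2$.

\begin{lemma}\label{hom}
Let $\alpha\ge1/2$, $m\le1$ and $t=b-a$. Uniformly in the drift,
$\E^vD(a,b)\le Ce^{C\gep t}$ with an absolute constant $C$, and
$\E^v|D(a,b)-1|\to0$ as $\gep(1+t)^2\to0$.
\end{lemma}

\begin{proof}
Integrating over the disorder gives $\E^vD\le E_{a,b}\prod_e(1+f(|e|))$, where
$f(s)=Cs^2\ind_{\{s\le1\}}$. Note that $\int fk\le C\gep$. We expand the product. The
term of order $j$ has expectation $(u^{*(j+1)}*(fk)^{*j})(t)/u(t)$. For $j\ge1$ the
function $u^{*(j+1)}(t)=2^{-j-1}t^{(j+1)\alpha-1}/\Gamma((j+1)\alpha)$ is
non-decreasing, so
\[
\E^vD\le\sum_{j\ge0}\frac{\Gamma(\alpha)\,(C\gep t^\alpha)^j}{\Gamma((j+1)\alpha)}.
\]
The series tends to $1$ as $\gep t^\alpha\to0$. It is at most $Ce^{C\gep t}$, as one
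sees from $z^{j\alpha}\le e^z\Gamma(j\alpha+1)$ with $z^\alpha=2C\gep t^\alpha$.

The same formula with $j=1$ and $f(s)=s^2$ gives $E_{a,b}\sum_e|e|^2\le C\gep t^2$.
Given the excursions, the variables $\log\cosh(X_e/2)-|e|/8$ are independent. For
$|e|\le1$ their means and variances are $O(|e|^2)$. So the product defining $D$ tends
to $1$ in probability under the joint law, and $\E^v(1-D)_+\to0$. Together with
$\E^vD\le1+o(1)$ this proves the lemma.
\end{proof}

\subsection{Technical theorem}\label{regimes}
We study three limits:
\[
\text{(A1) }\alpha\downarrow0,\ \nu=0;\qquad
\text{(A2) }\alpha=\tfrac12,\ \nu\uparrow\infty;\qquad
\text{(B) }\alpha\uparrow1,\ \nu=0.
\]
We write (A) for either of the first two. Fix $\sa>0$ and define the following objects,
with $\zeta$ as in \eqref{zeta}.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c}
&\text{(A)}&\text{(B)}\\\hline
Y_t&X_t&X_t/2+t/8\\
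(\sigma,r)&(1,m)&(1/2,\,2m-1)\\
g(t)&c_\alpha\chi^2k(t)&c_\alpha/2\\
T&\sa\,\zeta^{-2}(c_\alpha\chi)^{-2\theta}&(\pi\sa)^{1/2}(2/\gep)^{1/4}\\
\rho(dx),\ x>0&\sa\,x^{-1}e^{-x}dx&\sa\,e^{-x}dx
\end{array}
\]
In all cases $Y_t=\sigma B_t-\sigma^2rt/2$, $T\to\infty$ and $\int x\rho(dx)=\sa$. We
choose $m$ so that
\begin{equation}\label{choice}
r=\theta(1+1/T).
\end{equation}

\begin{theorem}\label{tech}
In each of the three limits, for $T$ large enough, $\tP>0$ if $\sa>1/2$ and $\tP=0$ if
$\sa<1/2$.
\end{theorem}

Put $\kappa=\theta^2\sigma^2/2$, so that $\E e^{\theta Y_t}=e^{-\kappa t/T}$. The table
is arranged so that, under the change of variable $x=\kappa t/T$,
\begin{equation}\label{rho}
T\,\zeta^2\,g(t)^\theta\,e^{-\kappa t/T}\,dt=(1+o(1))\,\rho(dx).
\end{equation}
In (A) this is an identity. In (B) it follows from $\zeta^2\to1/(32\pi)$,
$\kappa\to1/32$ and $c_\alpha^\theta\sim\gep^{1/2}$.

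We also set $\tau=T^{9/10}$. Since $T$ is of order $\alpha^{-2}$ in (A1), we have in
all cases
\begin{equation}\label{tau}
1/\alpha=o(\tau).
\end{equation}
Constants below may depend on $\sa$ and on auxiliary parameters that have been fixed,
but not on $T$. The exponent $\theta$ tends to $1$, $2/3$ or $1/2$, and Lemma
\ref{duf} will be applied at this limiting value.

\section{Proof of the theorems}\label{proofs}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}
Assume Theorem \ref{tech}. By monotonicity in $m$, the critical value of $r-\theta$ is
asymptotic to $\theta/T$ evaluated at $\sa=1/2$. In (A), the critical value of
$m-\theta$ is thus asymptotic to
\[
2\theta\zeta^2(c_\alpha\chi)^{2\theta}.
\]
In (A1) we have $\zeta\to1$ and $c_\alpha^{2\theta}\sim\alpha^2$, which gives
\eqref{at0}. In (A2) we have $2\theta\zeta^2=\frac{16}{27}2^{-2/3}\Gamma(2/3)^{-2}$ and
$c_\alpha\chi\sim(2\pi)^{-1/2}|\beta|^{-1}$, which gives \eqref{dep}. In (B),
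$m=(1+\theta)/2+\theta/(2T)$ and $(1+\theta)/2=3/4+O(\gep)$, which gives \eqref{at1}.

By \eqref{dep} and monotonicity, $K_c^\beta>2/3$ for every $\beta$. A convex
non-decreasing function that is constant on an interval is constant to the left of that
interval. This is excluded by \eqref{dep}, so $K_c^\beta$ is strictly increasing.\qed

\subsection{Scheme of the proof of Theorem \ref{tech}}
For an interval of length $\ell$, consider $\xi=M([0,\ell])^\theta/\ell$ and the
measure
\[
T\,\E[\xi;\,T^{-1}\log\xi\in dx].
\]
At $\ell=e^\tau$ it should be close to $\rho$, and it should then evolve according to
\eqref{DR}, with $s=T^{-1}\log\ell$. We prove one-sided versions of this picture.

Steps 1 to 3 treat $\sa>1/2$. We bound the initial measure from below, merge clusters
two at a time, and reach the criterion of Lemma \ref{crit}(ii).

Steps 4 to 6 treat $\sa<1/2$. A plain fractional moment would lose a constant factor.
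We use subadditive test functions that follow the first moment of the measure, until a
fractional moment is small enough to conclude.

\subsection{Step 1: lower bound at the first scale}

\begin{definition}
Let $\eta>0$ and let $\mu$ be a finite measure carried by finitely many points $x$ of
$\{\eta,2\eta,\dots\}$. We call $\mu$ attainable if, for all large $T$, there are a
length $\ell$, disjoint events $E_x$ and a bounded variable $\xi$, determined by the
increments of $B$ in $[0,\ell]$, such that
\[
\xi\le\frac{M([0,\ell])^\theta}\ell,\qquad\xi\ge e^{xT}\text{ on }E_x,\qquad
\xi=0\text{ outside }\bigcup_xE_x,
\]
and $T\,\E[\xi;E_x]\to\mu(x)$.
\end{definition}

The events can be made smaller, so it is enough to check that
$\liminf T\,\E[\xi;E_x]\ge\mu(x)$. Fix $0<x_1<x_2$. We prove that the measure
\begin{equation}\label{mu}
\mu(x)=\rho([x,x+\eta)),\qquad x\in\eta\mathbb N,\quad[x,x+\eta)\subset[x_1,x_2],
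\end{equation}
is attainable.

Take $\ell=e^\tau$ and
\[
\cR=\{(a,b):\ell/T\le a\le\ell-2\ell/T,\ \ x_1\le\kappa(b-a)/T\le x_2\}.
\]
Let $\PP_{a,b}$ be the law of the disorder tilted by $e^{\theta(Y_b-Y_a)}$. We claim
that
\begin{equation}\label{Mprime}
M([0,\ell])\ge M':=\int_\cR g(b-a)\,e^{Y_b-Y_a}D'(a,b)\,da\,db,
\end{equation}
where $0\le D'\le1$ and $D'(a,b)\to1$ in $\PP_{a,b}$-probability, uniformly on $\cR$.

In (B), take $D'=\min(1,2u(b-a)D)$ and use \eqref{short} and Lemma \ref{hom}. Here
$b-a$ is of order $T$ and $\gep$ is of order $T^{-4}$.

In (A), apply \eqref{marks} with marks on the negative excursions longer than $1$, and
keep the term $i=1$. This gives \eqref{Mprime} with
$D'=\min(1,\chi^-_a\chi^+_b/\chi^2)$, where
\[
\chi_a^-=\int_{a-\ell/T}^aG^\circ(s,a)\,ds,\qquad
\chi_b^+=\int_b^{b+\ell/T}G^\circ(b,s)\,ds.
\]
These variables are not affected by the tilt, and they have the same law by time
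reversal. Marks occur at rate $\bar k(1)=1/\Gamma(1-\alpha)\le1$. Therefore
\[
\chi^+_0/\chi\ge E'\Big[\exp\Big(\int_0^{\mathcal S_l}\Delta\,dX\Big);\
\mathcal S_l\le\ell/T\Big],
\]
where under $E'$ the marked jumps are deleted and $l$ is an independent exponential
variable of mean $\chi$. The expected time spent in negative excursions is
$\chi\int_0^1tk(t)\,dt\le C\alpha\chi\to0$, so the stochastic integral tends to $0$ in
probability. Also $P'(\mathcal S_l>\ell/T)\le C(\ell/T)^{-\alpha}\to0$ by \eqref{tau}.
This proves the claim.

Now put $\xi=(M')^\theta/\ell$ and $E_x=\{T^{-1}\log\xi\in[x,x+\eta)\}$. At the end we
set $\xi$ to zero outside these events. Writing $(M')^\theta=M'(M')^{\theta-1}$ gives
\begin{equation}\label{bias}
\E[\xi;E_x]=\frac1\ell\int_\cR g(b-a)^\theta e^{-\kappa(b-a)/T}\,
\E_{a,b}\big[D'(a,b)\,\Upsilon^{\theta-1};E_x\big]\,da\,db,
\end{equation}
where $\Upsilon=M'/(g(b-a)e^{Y_b-Y_a})$. This is an integral over $(a',b')\in\cR$,
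which we estimate under $\PP_{a,b}$.

The drift of $Y$ is $\sigma^2\theta/2+o(1)$ inside $[a,b]$ and $-\sigma^2\theta/2+o(1)$
outside. With probability tending to $1$, every centered increment of $Y$ over a
subinterval of $[0,\ell]$ of length $O(T)$ is $O(\sqrt{T\tau})=O(T^{0.95})$. On this
event, the pairs with $\max(|a'-a|,|b'-b|)>T^{0.96}$ contribute at most
$C\ell^2\exp(-cT^{0.96})=o(1)$ to $\Upsilon$.

For the other pairs $g(b'-a')/g(b-a)\to1$. After bounding $D'$ by $1$, the integral
factorizes. So, with probability tending to $1$,
\[
\Upsilon\le(1+o(1))(A^{1}+A^{2})(A^{3}+A^{4})+o(1).
\]
The variables $A^i$ come from the two sides of $a$ and the two sides of $b$. They are
independent, and each converges in law to $A_\infty$.

Also, $\Upsilon$ is bounded away from $0$ in probability. To see this, keep only the
pairs within distance $1$ of $(a,b)$. For these, the density of $\PP_{a,b}$ with respect
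to $\PP_{a',b'}$ is bounded in $L^2$, so $D'(a',b')\to1$ in $\PP_{a,b}$-probability.

It follows that $\log\xi=\kappa(b-a)+o(T)$ in $\PP_{a,b}$-probability. When
$\kappa(b-a)/T$ is a fixed point of $(x,x+\eta)$, Lemma \ref{duf} and Fatou's lemma
show that the expectation in \eqref{bias} is at least $\zeta^2-o(1)$, uniformly in $a$.
By \eqref{rho} and Fatou's lemma again, \eqref{mu} is attainable.

\subsection{Step 2: merging two clusters}
Let $\mu$ be attainable and let $\bar\mu$ be its translate by $-\eta$. We prove that
\begin{equation}\label{rec}
\mu'=(\bar\mu+\eta\,\bar\mu*\bar\mu)\big|_{(0,\infty)}
\end{equation}
is attainable.

Take $n=\lfloor e^{\eta T}\rfloor$ consecutive intervals of length $\ell$. Call an
interval active, with label $x$, if its copy of $E_x$ occurs. An interval is active with
probability at most $e^{-\eta T}\E\xi=o(1/n)$. We define $\xi'$ and a label for the
union of the intervals.

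If only interval $i$ is active, with label $x$, put $\xi'=\xi_i/n$ and assign the label
$x-\eta$. These events contribute $\mu(x)+o(1)$ to $T\E\xi'$.

If only intervals $i$ and $i+d$ are active, with labels $x$ and $y$, put
\[
\xi'=\frac{\xi_i\,\xi_{i+d}}{n(d+1)}\ge e^{(x+y-2\eta)T}
\]
and assign the label $x+y-2\eta$. These events contribute
\[
\frac{\mu(x)\mu(y)+o(1)}T\sum_{d=1}^{n-1}\frac{n-d}{n(d+1)}=\eta\,\mu(x)\mu(y)+o(1).
\]

In all other cases, and when the new label is $0$, put $\xi'=0$. By \eqref{glue},
$\xi'\le M([0,n\ell])^\theta/(n\ell)$. Hence $\mu'$ is attainable.

\subsection{Step 3: localization}
Let $\sa>1/2$. Write $\mu_i=\int x^i\mu(dx)$, $z=2\eta\mu_0$ and $\delta=2\mu_1-1$.
Choose $x_1,x_2$ with $\int_{x_1}^{x_2}x\rho(dx)>1/2$. Then choose $\eta$ so small that
the measure \eqref{mu} satisfies $0<z\le\delta/2$.

Under \eqref{rec} we have $\mu_1'=(\mu_1-z/2)(1+z)$, and
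\[
\delta'=\delta(1+z)-z^2,\qquad z'\le z(1+z/2),\qquad
\mu_2'\le\mu_2(1+z)+2\eta\mu_1^2.
\]
Hence $\delta'\ge\delta(1+z/2)$, and the condition $z\le\delta/2$ is preserved.

Suppose that $\mu_1\le1$ for all the iterates. Then $\delta$ stays bounded, so the
successive values of $z$ are summable. Consequently $\mu_2\le Cj$ after $j\ge1$
iterations. The Cauchy--Schwarz inequality gives $\mu_0\ge\mu_1^2/\mu_2\ge1/(4Cj)$,
which contradicts summability.

Thus, after a number of iterations that does not depend on $T$, we reach an attainable
measure with $\mu_1>1$. The corresponding variable satisfies $\E\xi\to0$ and
$\liminf\E[\xi\log\xi]>1$. Lemma \ref{crit}(ii) gives $\tP>0$ for large $T$.

\subsection{Step 4: coarse graining for the upper bound}
From now on $\sa<1/2$. We first show that it is enough to prove, for some $p\in(0,1)$,
that
\begin{equation}\label{goal}
\E\,\cG[[0,t],[0,t]]^p=O(t),\qquad\text{where}\quad
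\cG=\sum_{i\ge0}V\big((J+J^-)V\big)^i
\end{equation}
and the kernels $V$, $J$, $J^-$ are as follows.

In (B), $V$ is the kernel \eqref{short}, $J=k\ind_{(1,\infty)}$ and
$J^-(a,b)=J(b-a)e^{X_b-X_a}$. Then $\cG=G$ by \eqref{marks}, and Lemma \ref{crit}(i)
applies. We put $c_J=c_\alpha$.

In (A), mark the negative excursions with probability $\pi_-(t)=1-e^{-(3-m)t/2}$. Let
$\Delta^*\le\Delta$ be the indicator of the marked ones. We use Kahane's inequality
\cite{Kah}: if $U$ is a centered Gaussian field with bounded covariance on a finite
measure space and $0<p<1$, then $\E(\int e^{U-\E U^2/2})^p$ does not decrease when the
covariance is lowered pointwise.

Take $U=\int\Delta\,dB$, indexed by the marked paths that make up $G[[0,t],[0,t]]$, and
replace it by $\int\Delta^*dB$. This averages the weight of every unmarked excursion
over the disorder. The kernel $G^\circ$ in \eqref{marks} becomes deterministic. The
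reciprocal of its Laplace transform is
\[
\nu+\int k(t)(1-e^{-st})\,dt+\int k(t)\big(1-e^{-(3-m)t/2}e^{(1-m)t/2}e^{-st}\big)\,dt
=\nu+s^\alpha+(s+1)^\alpha.
\]
So it is the function $J$ of Lemma \ref{link}. We take
\[
V(a,b)=(k\pi_-)(b-a)\,e^{X_b-X_a},\qquad J^-=0,\qquad c_J=c_\alpha\chi^2.
\]
The modified Green kernel is $J+J\cG J$. Since $\int J\le1$, \eqref{goal} and Lemma
\ref{crit}(i) again give $\tP=0$.

In both cases, uniformly in the parameters,
\begin{equation}\label{Jtail}
J(t)\le(1+o(1))\,c_J\,t^{-1/\theta}\qquad(t\to\infty).
\end{equation}
Let $\cG_L$ be obtained from $\cG$ by replacing $J$ with $J\ind_{(0,L]}$, leaving $J^-$
unchanged. For $L<L'\le\infty$,
\begin{equation}\label{res}
\cG_{L'}=\sum_{i\ge0}\cG_L\big(J\ind_{(L,L']}\,\cG_L\big)^i.
\end{equation}

An integer $R\ge1$ and a number $q_0\in(0,1/2]$ will be fixed in Step 5. Put
\[
q=q_0/T,\qquad p=\theta(1+q),\qquad N=\lceil T\rceil.
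\]
For large $T$ we have $q\le\alpha/2$, hence $p<1$. Change $\tau$ by $o(1)$ so that
$Q=e^\tau$ is a multiple of $R$. At level $j\ge1$, the cells are
$I_{j,n}=[nQ^j,(n+1)Q^j)$ and the cutoff is $L_j=NQ^j$. Define
\begin{align*}
\xi_{j,n}&=Q^{-j}\big(c_J\,\cG_{L_j}[I_{j,0},I_{j,n}]\big)^\theta,\\
\rho_j(dx)&=\sum_{n\ge0}\E\big[\xi_{j,n};\,\log\xi_{j,n}+2\tau\in dx\big].
\end{align*}

Call a positive locally Lipschitz function $\psi$ admissible if
$0\le\psi'\le\alpha\psi$. Since $1-\theta=\alpha\theta$, the function
$W\mapsto W^\theta\psi(\theta\log W)$ is then non-decreasing, and its ratio to $W$ is
non-increasing. It is therefore subadditive. Put
\[
\sh(x)=\frac{\sinh(qx_+)}q,\quad\ch(x)=\cosh(qx_+),\qquad
\sS_j=\int\sh\,d\rho_j,\quad\sC_j=\int\ch\,d\rho_j.
\]
The functions $1$, $\ch$ and $\sh+2/\alpha$ are admissible, as are their translates. We
shall also keep track of the length of the clusters through the condition
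\begin{equation}\label{len}
\sum_{n\ge0}e^{n/N}\,\E\xi_{j,n}\le1.
\end{equation}

\subsection{Step 5: upper bound at the first scale}
We prove that $R$, $q_0$ and $\eta>0$ can be fixed so that, for large $T$, \eqref{len}
holds for $j=1$ and
\begin{equation}\label{init}
\sC_1\le C\,\frac{\log T}T,\qquad\sS_1\le\frac12-\eta.
\end{equation}

\subsubsection{A bound on chains}
Each of $V$, $J\ind_{(0,L_1]}$ and $J^-$ can be written
\[
f(b-a)\,e^{Y'_b-Y'_a}\,D'(a,b),
\]
where $Y'$ is $Y$, $0$ and $X$ respectively, $f$ is deterministic, and $\E^vD'\le1$. In
fact $D'=1$ except for $V$ in case (B), where Lemma \ref{hom} allows
$f(t)=Cu(t)e^{C\gep t}$. For $p'\in\{\theta,p\}$, associate with such a kernel the
numbers
\[
\cN(n)=\Big(\int_{(n-1)_+}^{n+1}f\Big)^{p'}\,\E e^{p'Y'_n},\qquad
\cN=\sum_{n\ge0}e^{n/L_1}\cN(n).
\]

Consider a product of $K$ such kernels, indexed by $i=1,\dots,K$. Fix integers
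$n_0\le\dots\le n_K$, and let $W$ be the integral of the product over successive
endpoints $b_i\in[n_i,n_i+1)$. We claim that
\begin{equation}\label{chain}
\E W^{p'}\le\prod_{i=1}^KC\,\cN_i(n_i-n_{i-1}).
\end{equation}
Put $U=\exp\sum_i(Y^i_{n_i}-Y^i_{n_{i-1}})$ and let $\widehat\E$ be the expectation
tilted by $U^{p'}$. Jensen's inequality gives
\[
\E W^{p'}\le\E U^{p'}\,\big(\widehat\E[W/U]\big)^{p'}.
\]
For fixed $(b_i)$ we have
\[
U^{-1}\exp\sum_i(Y^i_{b_i}-Y^i_{b_{i-1}})=\exp\Big(\int\varphi\,dB+O(K)\Big),
\]
where $\varphi$ is deterministic, bounded by $1$, and supported in the $K+1$ chosen
unit intervals. Absorb this factor into the measure, at a cost $C^K$. The total drift
of $B$ is then at most $2$. The factors $D'$ depend on non-overlapping intervals, so
they are independent, and each has mean at most $1$. Integrating over $(b_i)$ proves
\eqref{chain}.

By \eqref{choice} and $q_0\le1/2$, we have $\E e^{p'Y_n}\le e^{-cn/T}$. In (A), where
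$(\alpha\chi)^{2\theta}$ is of order $1/T$, Lemma \ref{link} gives
\[
\cN_V\le C\alpha^\theta\log T,\qquad\cN_J\le C(\chi^\theta+c_J^\theta\tau).
\]
In (B), $c_J^\theta$ is of order $T^{-2}$, and $\E e^{p'X_n}\le e^{-cn}$ because
$m\to3/4$. There
\[
\cN_V\le CT,\qquad\cN_J+\cN_{J^-}\le Cc_J^\theta\tau.
\]
In both cases
\begin{equation}\label{norms}
c_J^{p'}\cN_V\le C\,\frac{\log T}T,\qquad
\cN_V(\cN_J+\cN_{J^-})\le C\,\frac{\tau\log T}T.
\end{equation}

Expand $\cG_{L_1}$ and sum \eqref{chain}. The $Q$ choices of $n_0$ are compensated by
the factor $Q^{-1}$ in $\xi_{1,n}$, and we get
\[
\sum_ne^{n/N}\,\E\big[\xi_{1,n}+\xi_{1,n}^{1+q}\big]\le C\,\frac{\log T}T.
\]
This proves \eqref{len} for $j=1$. Since $\ch(\log\xi+2\tau)\le1+2\xi^q$, it also
proves the bound on $\sC_1$.

\subsubsection{The bound on $\sS_1$}
Let $\psi=\sh+2/\alpha$ and $\Phi(W)=W^\theta\psi(\theta\log W+\tau)$. Then
\[
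\sS_1\le\frac1Q\sum_n\E\,\Phi\big(c_J\cG_{L_1}[I_{1,0},I_{1,n}]\big).
\]
The function $\Phi$ is subadditive and satisfies
\begin{equation}\label{Phi}
\Phi(W)\le CT(W^\theta+W^p),\qquad\Phi(W)\le C\tau(W^\theta+W).
\end{equation}
For the second bound, use $\psi(\tau)\le C\tau$ when $W\le1$, and $\Phi(W)\le\Phi(1)W$
when $W>1$.

By \eqref{chain}, \eqref{norms} and \eqref{Phi}, the chains with more than one factor
contribute $O(\tau T^{-1}\log^2T)=o(1)$. We cut the remaining term $V$ into cells of
length $R$:
\[
\sS_1\le o(1)+\frac1R\sum_{n\ge-1}\E\Phi(W_n),\qquad
W_n=c_JV\big[[0,R),[(n+1)R,(n+2)R)\big].
\]
For $n\le0$ we have $\E W_n\le Cg(1)$, and $g(1)^\theta\le C/T$. By the second bound in
\eqref{Phi}, these two terms are $O(\tau/T)$.

For $n\ge1$, put $t=nR$. Then $W_n\le W_n^0+W_n^1$, where
\[
W_n^0=g(t)\,e^{Y_{R+t}-Y_R}\,AA'.
\]
The three random factors are independent, and $A,A'$ have the law of
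$\int_0^Re^{Y_s}ds$. In (A) we take $W_n^1=0$. In (B) we have $u\le1/2$ on $[1,\infty)$,
and we take for $W_n^1$ the integral of $g\,e^{Y_b-Y_a}(D(a,b)-1)_+$ over the two cells.
The proof of \eqref{chain} and Lemma \ref{hom} give
$\E(W_n^1)^{p'}\le CT^{-2}e^{-ct/T}$, with $C$ replaced by $o(1)$ when $t\le T^{3/2}$.
Hence $\sum_n\E\Phi(W_n^1)=o(1)$ by the first bound in \eqref{Phi}.

It remains to treat $W_n^0$. We have
\[
\E(W_n^0)^\theta=g(t)^\theta e^{-\kappa t/T}(\E A^\theta)^2.
\]
Under the law tilted by $(W_n^0)^\theta$, the variable $\theta(Y_{R+t}-Y_R)$ is Gaussian
with mean $\kappa t(1-1/T)$ and variance $2\kappa t$. It is independent of $\log(AA')$,
whose exponential moments are bounded uniformly in $T$.

Put $x=\kappa t/T$. The tilted expectation of $\psi(\theta\log W_n^0+\tau)$ is therefore
\[
T\Big(\frac{\sinh(q_0x)}{q_0}+o(1)\Big),
\]
uniformly for $x$ in compact subsets of $(0,\infty)$. For all $t$ it is at most
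$C(\tau+t)e^{3x/4}$, because $g(t)\le1$ and $\sh(y)\le y_+e^{qy}$. So the terms with
$x\le x_1$ or $x\ge x_2$ contribute at most $C(x_1+e^{-x_2/8})+o(1)$. By \eqref{rho},
\[
\limsup_{T\to\infty}\sS_1\le\Big(\frac{\E A_R^\theta}{\zeta R}\Big)^2
\int\frac{\sinh(q_0x)}{q_0}\,\rho(dx),
\]
where the prefactor is evaluated at the limiting value of $\theta$. By Lemma \ref{duf},
the right-hand side tends to $\sa<1/2$ as $R\to\infty$ and $q_0\to0$. This proves
\eqref{init}.

\subsection{Step 6: iteration and delocalization}
All error terms in this step are uniform in $j$. Apply \eqref{res} with $L=L_j$ and
$L'=L_{j+1}$, and specify the level $j$ cell of every endpoint.

A factor $J\ind_{(L_j,L_{j+1}]}$ joins cells whose indices differ by some $d\in[N,NQ]$.
By \eqref{Jtail}, it satisfies $(J/c_J)^\theta\le\gamma/(dQ^j)$, where $\gamma=1+o(1)$.
Consider a term $W$ with $K$ factors $\cG_{L_j}$, whose cell displacements are
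$n_1,\dots,n_K$. Then
\begin{equation}\label{term}
Q^{-j-1}(c_JW)^\theta\le\frac1Q\prod_{i=1}^K\xi^{(i)}\prod_{i=1}^{K-1}\frac\gamma{d_i}.
\end{equation}
The variables $\xi^{(i)}$ are independent, with the laws of $\xi_{j,n_i}$. There are $Q$
choices for the first cell, and $\sum_{d=N}^{NQ}\gamma/d=(1+o(1))\tau$. For admissible
$\psi$, subadditivity and monotonicity therefore give
\begin{equation}\label{flow}
\int\psi\,d\rho_{j+1}\le\int\psi(x-\tau)\,\rho_j(dx)
+\sum_{K\ge2}\big((1+o(1))\tau\big)^{K-1}\int\psi\,d\rho_j^{*K}.
\end{equation}

Suppose that at level $j$ we have \eqref{len} and
\begin{equation}\label{hyp}
\sS_j\le\tfrac12-\eta,\qquad\sC_j\ge T^{-2},\qquad\tau\sC_j\le T^{-1/20}.
\end{equation}

We first check \eqref{len} at level $j+1$. The term in \eqref{term} ends in a level
$j+1$ cell of index at most $1+(\sum n_i+\sum d_i)/Q$. Moreover
\[
\sum_ne^{n/(NQ)}\,\E\xi_{j,n}\le e\,\sC_j+\sum_{n>NQ}e^{-n/(2N)}\le3\sC_j.
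\]
So the left-hand side of \eqref{len} at level $j+1$ is at most
$e\sum_{K\ge1}(3\sC_j)^K(3\tau)^{K-1}\le1$.

Next we use the inequalities
\[
\ch(x+y)\le2\ch(x)\ch(y),\qquad\sh(x+y)\le\sh(x)\ch(y)+\ch(x)\sh(y).
\]
They give $\int\ch\,d\rho_j^{*K}\le2^{K-1}\sC_j^K$ and
$\int\sh\,d\rho_j^{*K}\le K2^{K-2}\sS_j\sC_j^{K-1}$ for $K\ge2$. From \eqref{flow} with
$\psi=\ch$ and with $\psi=\sh+2/\alpha$, we obtain
\begin{align}
\sC_{j+1}&\le\sC_j(1+3\tau\sC_j),\label{Crec}\\
\sS_{j+1}&\le\int\sh(x-\tau)\,\rho_j(dx)+(2+o(1))\,\tau\sC_j\sS_j+O(\sC_j/\alpha).
\label{Srec}
\end{align}
For $x\ge\tau$ we have $\sh(x)-\sh(x-\tau)\ge\tau e^{-q\tau}\ch(x)$. The region $x<\tau$
is negligible, because \eqref{len} gives
\[
\rho_j((-\infty,\tau))=\sum_n\E[\xi_{j,n};\xi_{j,n}<1/Q]
\le\sum_n\min(Q^{-1},e^{-n/N})=o(T^{-2}).
\]
Inserting these bounds and \eqref{tau} into \eqref{Srec}, we find
\begin{equation}\label{drop}
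\sS_{j+1}\le\sS_j-\tau\sC_j\big(1-2\sS_j-o(1)\big)\le\sS_j-\eta\,\tau\sC_j.
\end{equation}

By \eqref{init} we can start this iteration, unless $\sC_1<T^{-2}$ already. If
\eqref{hyp} holds at levels $1,\dots,j$, then \eqref{drop} gives
$\sum_{i\le j}\tau\sC_i\le1/(2\eta)$. By \eqref{Crec} and \eqref{init},
\[
\tau\sC_{j+1}\le e^{3/(2\eta)}\,\tau\sC_1\le T^{-1/20}
\]
for large $T$. Hence the only condition in \eqref{hyp} that can fail is
$\sC_j\ge T^{-2}$. It must fail at some level $j$, since $\sum_i\tau\sC_i$ is bounded.

At that level,
\[
\sum_n\E\xi_{j,n}^{1+q}\le2\sC_j<2T^{-2},\qquad
\sum_{d\ge N}(\gamma/d)^{1+q}\le2T/q_0.
\]
The product of these two sums is less than $1$ for large $T$. Apply \eqref{res} with
$L=L_j$ and $L'=\infty$, and raise \eqref{term} to the power $1+q$. Since
$p=\theta(1+q)<1$, summing the resulting geometric series gives
\[
\sum_n\E\,\cG[I_{j,0},I_{j,n}]^p<\infty.
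\]
By stationarity and subadditivity, \eqref{goal} follows. This completes the proof of
Theorem \ref{tech}.\qed

\section{Appendix}

\subsection{Proof of Lemma \ref{duf}}
Dufresne's identity \cite{Duf} states that $2/(\sigma^2A_\infty)$ has density
$x^{\theta-1}e^{-x}/\Gamma(\theta)$ on $(0,\infty)$. It gives
$\theta\,\E A_\infty^{\theta-1}=\zeta$, and
\[
\E(A_\infty+A_\infty')^{\theta-1}
=\Big(\frac{\sigma^2}2\Big)^{1-\theta}\frac1{\Gamma(\theta)^2}
\int_0^\infty\!\!\int_0^\infty(x+y)^{\theta-1}e^{-x-y}\,dx\,dy=\zeta,
\]
since the double integral equals $\Gamma(\theta+1)$.

Put $Y_t=\sigma B_t-\sigma^2\theta t/2$. Tilting by the martingale $e^{\theta Y_R}$
reverses the drift of $Y$. Under the tilted law, time reversal shows that $e^{-Y_R}A_R$
has the original law of $A_R$. Hence
\[
\frac d{dR}\E A_R^\theta=\theta\,\E\big[e^{\theta Y_R}(e^{-Y_R}A_R)^{\theta-1}\big]
=\theta\,\E A_R^{\theta-1}.
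\]
The right-hand side is finite for $R>0$ and decreases to $\zeta$ as $R\to\infty$. This
gives the remaining equality in \eqref{zeta}.\qed

\begin{thebibliography}{99}

\bibitem{BCPSZ} Q. Berger, F. Caravenna, J. Poisat, R. Sun and N. Zygouras,
\emph{The critical curve of the random pinning and copolymer models at weak coupling},
Comm. Math. Phys. 326 (2014), arXiv:1301.5308.

\bibitem{BG} T. Bodineau and G. Giacomin,
\emph{On the localization transition of random copolymers near selective interfaces},
J. Stat. Phys. 117 (2004), 801--818.

\bibitem{BGLT} T. Bodineau, G. Giacomin, H. Lacoin and F. L. Toninelli,
\emph{Copolymers at selective interfaces: new bounds on the phase diagram},
J. Stat. Phys. 132 (2008), 603--626.

\bibitem{BdH} E. Bolthausen and F. den Hollander,
\emph{Localization transition for a polymer near an interface},
Ann. Probab. 25 (1997), 1334--1366.

\bibitem{BdHO} E. Bolthausen, F. den Hollander and A. A. Opoku,
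\emph{A copolymer near a selective interface: variational characterization of the free
energy}, Ann. Probab. 43 (2015), arXiv:1110.1315.

\bibitem{CG} F. Caravenna and G. Giacomin,
\emph{The weak coupling limit of disordered copolymer models},
Ann. Probab. 38 (2010), arXiv:0907.5076.

\bibitem{CGG} F. Caravenna, G. Giacomin and M. Gubinelli,
\emph{A numerical approach to copolymers at selective interfaces},
J. Stat. Phys. 122 (2006), 799--832.

\bibitem{CGT} F. Caravenna, G. Giacomin and F. L. Toninelli,
\emph{Copolymers at selective interfaces: settled issues and open problems},
arXiv:1010.5587.

\bibitem{CEGM} P. Collet, J.-P. Eckmann, V. Glaser and A. Martin,
\emph{Study of the iterations of a mapping associated to a spin glass model},
Comm. Math. Phys. 94 (1984), 353--370.

\bibitem{DGLT} B. Derrida, G. Giacomin, H. Lacoin and F. L. Toninelli,
\emph{Fractional moment bounds and disorder relevance for pinning models},
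Comm. Math. Phys. 287 (2009), arXiv:0712.2515.

\bibitem{DR} B. Derrida and M. Retaux,
\emph{The depinning transition in presence of disorder: a toy model},
J. Stat. Phys. 156 (2014), 268--290.

\bibitem{Duf} D. Dufresne,
\emph{The distribution of a perpetuity, with applications to risk theory and pension
funding}, Scand. Actuar. J. (1990), 39--79.

\bibitem{dHO} F. den Hollander and A. A. Opoku,
\emph{Copolymer with pinning: variational characterization of the phase diagram},
J. Stat. Phys. 152 (2013).

\bibitem{Kah} J.-P. Kahane, \emph{Sur le chaos multiplicatif},
Ann. Sci. Math. Qu\'ebec 9 (1985), 105--150.

\bibitem{Mon} C. Monthus,
\emph{On the localization of random heteropolymers at the interface between two
selective solvents}, Eur. Phys. J. B 13 (2000), 111--130.

\bibitem{Pet} N. P\'etr\'elis,
\emph{Copolymer at selective interfaces and pinning potentials: weak coupling limits},
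arXiv:math/0609814.

\bibitem{TC} L.-H. Tang and H. Chat\'e,
\emph{Rare-event induced binding transition of heteropolymers},
Phys. Rev. Lett. 86 (2001), arXiv:cond-mat/0007350.

\bibitem{T08} F. L. Toninelli,
\emph{Disordered pinning models and copolymers: beyond annealed bounds},
Ann. Appl. Probab. 18 (2008), arXiv:0709.1629.

\bibitem{T09} F. L. Toninelli,
\emph{Coarse graining, fractional moments and the critical slope of random copolymers},
Electron. J. Probab. 14 (2009), arXiv:0806.0365.

\end{thebibliography}
\end{document}
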